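\documentclass[12pt]{article}

\usepackage{amssymb,latexsym,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\prf}{\noindent{\bf Proof.}\ }
\newcommand{\prfe}{\hspace*{\fill}$\Box$\par\smallskip}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sign}{\mathrm{sign}\,}

\begin{document}
\sloppy

\title{Islands of orbital stability near anti-de Sitter space
for the Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Moschidis, anti-de Sitter space is an unstable solution of the
spherically symmetric Einstein-massless Vlasov system with a reflecting
boundary. The instability of this space is conjectured to coexist with islands
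of stability around nearby equilibria. We prove that such islands exist in the
sense of orbital stability, for massless and for massive particles, and that
their opening angle stays positive as the mass tends to zero. We also give a
criterion for the nonlinear stability of steady states of any size. The
estimates hold on the whole domain of outer communication of the spherically
symmetric perturbed solution, even if a black hole forms. They rest on a new
inequality which bounds the angular momenta of the particles that have entered
a sphere in terms of its area.
\end{abstract}

\section{Introduction}

A negative cosmological constant confines matter as a box would. We study a
collisionless gas of particles of rest mass $\mu\geq 0$ in such a box, i.e.,
the spherically symmetric Einstein-Vlasov system with $\Lambda=-3$. The part of
spacetime which can be seen from infinity is foliated by the outgoing light
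cones $u=\mathrm{const}$ from the center. In terms of the area radius $r$ and
the renormalized Hawking mass $m$ the metric reads
\[
ds^2=-\chi^2A\,du^2-2\chi\,du\,dr+r^2ds^2_{S^2},\qquad A=1+r^2-\frac{2m}{r}.
\]
A particle with momentum $p$ has the coordinates
$z=(r,P,\ell)\in Z:=\,]0,\infty[^3$, where $P=-p_r=\chi p^u$ and $\ell$ is the
modulus of its angular momentum. We put
\[
q^2:=\mu^2+\frac{\ell^2}{r^2},\qquad
K:=\frac12\Bigl(AP+\frac{q^2}{P}\Bigr),\qquad E:=\chi K=-p_u,
\]
and $d\omega:=8\pi^2\ell\,d\ell\,dP$, $dz:=d\omega\,dr$. The phase space
density $f=f(u,z)\geq0$ has the energy-momentum tensor
$T_{\alpha\beta}=(4\pi r^2)^{-1}\int p_\alpha p_\beta f\,d\omega/P$, averaged
over the directions of the angular momentum, and
\begin{gather}
\partial_uf-\partial_PE\,\partial_rf+\partial_rE\,\partial_Pf=0,\label{vlasov}\\
\partial_rm=\int Kf\,d\omega,\qquad m(u,0)=0,\label{mr}\\
\partial_r\chi=\chi\int\frac Pr\,f\,d\omega,\qquad \chi(u,\infty)=1,\label{chir}\\
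\partial_um=\int K\,\partial_PE\,f\,d\omega.\label{mu}
\end{gather}
The remaining Einstein equation follows from these. Massless particles reach
$r=\infty$ in finite time and are reflected there. The vacuum solution is
anti-de Sitter space (AdS).

Since nothing can disperse, {\sc Dafermos} and {\sc Holzegel} \cite{DH}
conjectured that AdS is unstable, and {\sc Bizo\'n} and {\sc Rostworowski}
\cite{BR} found numerically that the energy of a weak scalar field moves to
small scales until it collapses. For the system above with $\mu=0$,
{\sc Moschidis} \cite{M1,M2} proved well-posedness and showed that arbitrarily
small data can form black holes.

The complementary question is which small solutions escape this turbulence.
{\sc Dias, Horowitz, Marolf}, and {\sc Santos} \cite{DHMS} argued that families
of equilibria which branch off AdS are nonlinearly stable, so that each is
surrounded by an {\em island of stability}. They drew these islands with a cusp
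at AdS, whereas \cite{DY} argues for a positive opening angle. The evidence
consists of numerical simulations \cite{BLL,MR}, of resonant approximations, in
which additional conserved quantities play a role \cite{GMLL}, and of long-time
results for model equations on a fixed AdS background \cite{CS}. For the
Einstein-Vlasov system with $\Lambda<0$, Cauchy stability of AdS on bounded time
intervals is shown in \cite{M1}, and static solutions with $\mu>0$ are
constructed in \cite{AFT}. We know of no result on the stability of a
non-vacuum solution of this system.

Steady states are obtained from the ansatz $f_0=F(E_0,\ell)$; a subscript $0$
always refers to the steady state. The mass $M=m(u,\infty)$ and the Casimir
functionals $\int\Theta(f,\ell)\,dz$ are conserved. If $F$ decreases in $E$,
then $f_0$ is a critical point of the sum of the mass and a suitable Casimir
functional. With $F':=\partial_EF(E_0,\ell)$ the quadratic part of this sum is
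\begin{equation}\label{secvar}
\cA(g):=\frac12\int_{\{F'\neq0\}}\frac{g^2}{|F'|}\,dz-\int H_g(r)\,\frac Pr\,g\,dz,
\qquad H_g(R):=\int_{\{r<R\}}E_0\,g\,dz .
\end{equation}
For $\Lambda=0$ the corresponding form is the basis of the linear theory
\cite{HLR,HR,IT}. The review \cite{R} explains why the passage to nonlinear
stability is much harder than for the Vlasov-Poisson system.

The obstacle can be read off from (\ref{mr}). A particle contributes $K$ to the
mass, and $K$ can be as small as $q\sqrt A$. To make $A$ almost vanish at a tiny
radius $R$ costs only a mass of about $R/2$, and particles stored there weigh
almost nothing, cf.\ \cite{HTWW} for the fluid case. So no energy barrier
protects the steady state. Nor can we hope to assume that $A$ stays away from
zero, since concentration at the center is just what the AdS instability
produces.

We show that the dynamics does not allow this storage. If particles have come
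from radius $2R$ to radii below $R$, then the sum of their $\ell$ is at most a
universal multiple of $R^2$, however long this took and however strong the
field is. Since $\ell$ is conserved and few particles have small $\ell$, only
$O(R^{4/3})$ particles of the steady state can be stored at a cost of order
$R$. This restores the energy barrier. The inequality has the form of
{\sc Bousso}'s entropy bound \cite{Bo}, with angular momentum in place of
entropy. Its proof uses the weighted Raychaudhuri estimate of
{\sc Flanagan, Marolf}, and {\sc Wald} \cite{FMW} for one class of particles,
and estimates in null coordinates of the type introduced by {\sc Dafermos} and
{\sc Rendall} \cite{DR1,DR2} for the others. For large steady states we also
use the compactness argument of {\sc Guo} and {\sc Rein} \cite{GR}, in which
$\ell$-dependent Casimir functionals become linear constraints on a normalized
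limit.

In Section~2 we state the results and reduce stability to the angular momentum
inequality and a coercivity estimate. These are proven in Sections~3 and~4. In
Section~5 we show that the islands contain a dense set of global solutions
which collapse at the center. The small steady states are constructed in an
appendix.

\section{Main results}

A {\em state} is an integrable function $f\geq0$ on $Z$ for which (\ref{mr})
has a bounded, absolutely continuous solution $m$ with $\inf A/(1+r^2)>0$. If
$f$ and $f_0$ are any two states and $h=m-m_0$, then $K=K_0-hP/r$. Hence
\begin{equation}\label{hode}
h'+\frac hr\int Pf\,d\omega=\int K_0\,(f-f_0)\,d\omega,\qquad
|h|'\leq\int K_0\,|f-f_0|\,d\omega .
\end{equation}
In particular $f$ determines $m$. We use the distance
\[
d(f,f_0):=\int|f-f_0|\,dz+\|m-m_0\|_\infty .
\]
A {\em Casimir function} is a measurable function $\Theta=\Theta(s,\ell)$ with
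$\Theta(0,\ell)=0$ which is Lipschitz in $s\geq0$, with a constant
$\mathrm{Lip}\,\Theta$ that does not depend on $\ell$.

By a {\em solution} we mean a smooth solution of the Einstein-Vlasov system of
the above form on $\{0\leq u<u_+\}$, $u_+\leq\infty$, with a regular center and
locally bounded momenta, such that each $f(u)$ is a state and
\begin{equation}\label{cons}
M\ \text{ and }\ \int\Theta(f(u),\ell)\,dz\ \text{ are independent of }u
\end{equation}
for all Casimir functions. The boundary condition enters only through
(\ref{cons}), which holds if the particles are reflected at infinity or do not
reach it. For $\mu=0$, smooth compatible data on $\{u=0\}$ with bounded support
in phase space, for example states in $C_c^\infty(Z)$, have a unique maximal
development with reflecting boundary \cite[Thm.~1.1]{M1}. Its domain of outer
communication is a solution in our sense, which we call the {\em maximal
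solution}.

We assume that $F\in C(\R\times[0,\infty[)$ vanishes for $E\geq E_*$, where
$E_*>0$, and that it is non-increasing and Lipschitz in $E$ with a constant
$\lambda$. Only the values for $E>0$ affect the steady state, so the King
profile and the polytropes $(E_*-E)_+^k$, $k\geq1$, are included. A {\em steady
state with profile $F$} is a state $f_0$ such that $f_0=F(\chi_0K_0,\ell)$, with
$\chi_0$ given by (\ref{chir}), and
\[
a:=\min\Bigl\{\chi_0(0),\ \inf\frac{A_0}{1+r^2}\Bigr\}>0 .
\]
Let $\bar K:=\frac12((1+r^2)P+q^2/P)$ be the particle energy in AdS, so that
$a^2\bar K\leq E_0\leq K_0\leq\bar K$.

\begin{lemma}\label{exist}
Let $F$ be as above with $\lambda=1$. For small $\varepsilon>0$ there is a
steady state $f_\varepsilon$ with profile $\varepsilon F$ such that $a\geq1/2$,
$m_\varepsilon(r)\leq C\varepsilon\min\{r^3,1\}$, and
\[
\int(1+\bar K)\,|f_\varepsilon-\varepsilon F(\bar K,\ell)|\,dz\leq C\varepsilon^2 .
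\]
\end{lemma}

These steady states tend to AdS as $\varepsilon\to0$. They are non-trivial for
small $\varepsilon$ if $F(E,\ell)>0$ at some point with $E>\mu+\ell$. Our first
theorem says that they are stable, uniformly in $\varepsilon$.

\begin{theorem}\label{small}
There are constants $\varepsilon_0,C>0$, depending only on $E_*$, with the
following property. If $0<\varepsilon\leq\varepsilon_0$, $\eta>0$, and $f$ is a
solution with $d(f(0),f_\varepsilon)\leq\eta$, then for all $u\in[0,u_+[$,
\[
d(f(u),f_\varepsilon)\leq C\bigl(\eta+\sqrt{\varepsilon\eta}\bigr),
\qquad A(u,r)\geq\tfrac12A_\varepsilon(r)\ \text{ for } r\geq C\eta .
\]
\end{theorem}

For a general steady state let $\cX$ be the space of all functions $g$ on $Z$
which vanish where $F'=0$ and satisfy $\int_{\{F'\neq0\}}g^2/|F'|\,dz<\infty$
and
\begin{equation}\label{constr}
\int\psi(f_0,\ell)\,g\,dz=0\quad\text{for all }\psi\in C_b^1([0,\infty[^2).
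\end{equation}
These are the perturbations which preserve the Casimir functionals to first
order. The function $F'$ is defined almost everywhere on $Z$, because $E_0$ is a
smooth function of $P$ with only one critical point.

\begin{theorem}\label{large}
Let $f_0$ be a steady state with $\cA(g)>0$ for all $g\in\cX\setminus\{0\}$.
Then there are $\delta,C>0$ such that every solution with
$d(f(0),f_0)\leq\eta$, $0<\eta\leq\delta$, satisfies for all $u\in[0,u_+[$,
\[
d(f(u),f_0)\leq C\sqrt\eta,\qquad
A(u,r)\geq\tfrac12A_0(r)\ \text{ for } r\geq C\eta .
\]
\end{theorem}

\noindent{\bf Remark:}
(a) The constants do not depend on $u_+$, on $\|f(0)\|_\infty$, on the support
of $f$, or on a lower bound for $A$.

(b) Let $f(0)=\varepsilon g$ with
$\int(1+\bar K)|g-F(\bar K,\ell)|\,dz\leq\delta\leq1$. By (\ref{hode}) and
Lemma~\ref{exist} we can take $\eta=C\varepsilon(\delta+\varepsilon)$, and for
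all $u<u_+$ and $R>0$,
\[
\int\bigl|\varepsilon^{-1}f(u)-F(\bar K,\ell)\bigr|\,dz\leq C\sqrt{\delta+\varepsilon},
\qquad
\varepsilon^{-1}m(u,R)\leq C\bigl(R^3+\sqrt{\delta+\varepsilon}\bigr).
\]
For small $\delta$ this is a cone of data with vertex at AdS and fixed opening
angle, for which only a small fraction of the mass ever concentrates at the
center.

(c) We do not prove that $u_+=\infty$ for every maximal solution, which is a
question of cosmic censorship. Neither do we prove the stronger form of the
island conjecture, that data close to $f_\varepsilon$ in a smooth norm form no
black hole at all. The theorems say that collapse is confined to radii of order
$\eta$ and leaves the rest of the system intact.

\smallskip

In the metric $d$ collapse does occur, so the restriction $r\geq C\eta$ cannot
be dropped. At the same time we get a dense set of data for which the estimates
hold for all $u\geq0$.

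\begin{proposition}\label{collapse}
Let $\mu=0$. Every state is the limit, with respect to $d$, of states in
$C_c^\infty(Z)$ whose maximal solutions have $u_+=\infty$ and $\inf A=0$.
\end{proposition}

The stability theorems follow from two results. For a given solution let
$W(u_1,R)$ be the set of all $z\in Z$ with $r\leq R$ such that the trajectory
which is at $z$ at time $u_1$ had $r=2R$ at some time $u\in[0,u_1]$.

\begin{theorem}\label{area}
There is a universal constant $C_0$ such that for every solution, all
$u_1\in[0,u_+[$, and all $0<R\leq1$,
\[
\int_{W(u_1,R)}\ell\,f(u_1,z)\,dz\leq C_0R^2 .
\]
\end{theorem}

On a set $\{\bar K\leq k\}$ we have $P\leq2k/(1+r^2)$ and
$\ell\leq kr/\sqrt{1+r^2}$. Hence, with $C=C(k)$,
\begin{equation}\label{vol}
\int_{\{\bar K\leq k\}}\Bigl(1+\frac Pr\Bigr)^2dz\leq C,\quad
\int_{\{\bar K\leq k,\,r\leq R\}}dz\leq CR^3,\quad
\int_{\{\bar K\leq k,\,\ell\leq j\}}dz\leq Cj^2 .
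\end{equation}
A steady state $f_0$ is bounded and supported in such a set. Let
$d(f(0),f_0)\leq\eta$, and count the particles in $\{r\leq R\}$ at time $u$,
where $R\leq1$. Those outside $W(u,R)$ started in $\{r<2R\}$, so by Liouville's
theorem their number is at most $CR^3+\eta$. The number of particles with
$\ell\leq R^{2/3}$ is conserved and is at most $CR^{4/3}+\eta$. By
Theorem~\ref{area} at most $C_0R^{4/3}$ particles remain. Thus there is a
constant $C_1$, depending only on $a$, $E_*$, and an upper bound for $\lambda$,
such that $f(u)$ belongs for all $u$ to the class $\cS_\eta$ of states with
\begin{gather}
M\leq M_0+\eta,\label{S1}\\
\Bigl|\int\bigl(\Theta(f,\ell)-\Theta(f_0,\ell)\bigr)dz\Bigr|
\leq\eta\,\mathrm{Lip}\,\Theta\quad\text{for all Casimir functions},\label{S2}\\
\int_{\{r\leq R\}}f\,dz\leq C_1R^{4/3}+2\eta\quad\text{for }0<R\leq1 .\label{S3}
\end{gather}
The second result does not involve the dynamics.

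\begin{theorem}\label{coerc}
\begin{itemize}
\item[(a)] There are $\varepsilon_0,C>0$, depending only on $E_*$, such that for
$f_0=f_\varepsilon$ with $\varepsilon\leq\varepsilon_0$, all $\eta>0$, and all
$f\in\cS_\eta$ we have $d(f,f_0)\leq C(\eta+\sqrt{\varepsilon\eta})$.
\item[(b)] Let $f_0$ be as in Theorem~\ref{large}. There are $\sigma_1,C>0$ such
that $d(f,f_0)\leq C\sqrt\eta$ for all $0<\eta\leq1$ and all $f\in\cS_\eta$ with
$\|m-m_0\|_\infty\leq\sigma_1$.
\end{itemize}
In both cases $A(r)\geq A_0(r)/2$ for $r\geq C\eta$.
\end{theorem}

\noindent{\bf Proof of Theorems~\ref{small} and~\ref{large}.}
We have seen that $f(u)\in\cS_\eta$, so Theorem~\ref{small} follows from
part~(a). For Theorem~\ref{large} choose $\delta\leq1$ with
$\max\{\delta,C\sqrt\delta\}<\sigma_1$. The function $m$ is continuous and
increases in $r$ to the constant $M$. By Dini's theorem this convergence is
locally uniform in $u$, and so $u\mapsto\|m(u)-m_0\|_\infty$ is continuous. It
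starts below $\sigma_1$, and by part~(b) it cannot take the value $\sigma_1$.
Hence part~(b) applies for all $u<u_+$.
\prfe

\section{Proof of Theorem~\ref{area}}

In this section $C$ denotes universal constants. With $R_k=2^{-k}R$ the set
$W(u_1,R)$ is covered by the sets $W(u_1,R_k)\cap\{r>R_k/2\}$, $k\geq0$. It
therefore suffices to estimate the integral over
\[
W':=W(u_1,R)\cap\{r>R/2\}.
\]
We identify three quantities whose sums over the particles are controlled by
the field equations (Subsection~\ref{budgets}). Then we show that for each
particle in $W'$ one of them dominates $\ell$ (Subsection~\ref{alternative}).

\subsection{Three integral bounds}\label{budgets}

A dot denotes the derivative along a trajectory with respect to its affine
parameter $\tau$. We have
\begin{equation}\label{rdot}
\dot r=\frac12\Bigl(\frac{q^2}P-AP\Bigr),\qquad |\dot r|\leq K,\qquad
\frac{dr}{du}=-\partial_PE=\frac\chi2\Bigl(\frac{q^2}{P^2}-A\Bigr).
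\end{equation}
Since $m\geq0$ and $A>0$,
\begin{equation}\label{trivial}
0<A\leq5\ \text{ and }\ 0\leq m\leq5R\quad\text{for } r\leq2R .
\end{equation}

On the cone $u=u_1$ let $b(r):=\int_{R/4}^r\chi(u_1,s)\,ds$ and
$\zeta(z):=2b(r)P/\chi(u_1,r)$. By (\ref{chir}) and an integration by parts,
cf.\ \cite{FMW},
\begin{equation}\label{bud1}
\int_{W'}\zeta f\,dz\leq2R\int_{R/4}^Rb\,\partial_r\Bigl(-\frac1\chi\Bigr)dr
\leq2R\int_{R/4}^R\frac{b'}\chi\,dr\leq2R^2 .
\end{equation}
By (\ref{mr}),
\begin{equation}\label{bud2}
\int_{W'}Kf\,dz\leq m(u_1,R)\leq5R .
\end{equation}

The ingoing radial null curves solve $dr/du=-\chi A/2$. Let $\Gamma$ be the part
with $u\geq0$ and $r\leq2R$ of the one which ends at $(u_1,R/4)$. By
(\ref{rdot}) particles cross $\Gamma$ in one direction only, and their flux is
$\frac12\chi q^2P^{-2}f\,d\omega\,du$. Along $\Gamma$, (\ref{mr}) and (\ref{mu})
give
\[
-\frac{dm}{du}=\int K\,\frac{\chi q^2}{2P^2}\,f\,d\omega .
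\]
For $z\in W'$ follow the trajectory backwards until it meets $\Gamma$ or
$\{r=2R\}$. Let $K_\Gamma(z)$ be the value of $K$ at that point if it lies on
$\Gamma$, and $K_\Gamma(z):=0$ otherwise. Since the particle current is
conserved, the last identity and (\ref{trivial}) imply that
\begin{equation}\label{bud3}
\int_{W'}K_\Gamma f\,dz\leq5R .
\end{equation}

\subsection{An alternative for a single particle}\label{alternative}

\begin{lemma}\label{alt}
There is a universal constant $\vartheta>0$ such that on $W'$,
\[
\ell\leq\max\{\zeta/\vartheta,\ RK,\ RK_\Gamma\}.
\]
\end{lemma}

Together with (\ref{bud1})--(\ref{bud3}) this proves Theorem~\ref{area}.

\smallskip

\prf
Assume that the estimate fails at $z\in W'$. Let $x=(u_1,r)$ be the position of
this particle and $q_1$ the value of $q$ there. Let $y$ be the point where its
trajectory, followed backwards, first meets $\Gamma$ or $\{r=2R\}$, and let
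$\gamma$ be its path from $y$ to $x$ in the $(u,r)$-plane. Since
$\ell\leq Rq_1$,
\begin{equation}\label{fail}
\zeta<\vartheta Rq_1,\qquad|\dot r(x)|<q_1,\qquad
|\dot r(y)|<q_1\ \text{ if } y\in\Gamma .
\end{equation}
We show that this is impossible for small $\vartheta$.

\smallskip
\noindent{\em Null coordinates.}\\
Let $v$ be constant along ingoing null curves and equal to $\kappa\,b(r)$ on the
cone $u=u_1$, where the constant $\kappa>0$ is fixed below. Then $v=0$ on
$\Gamma$, and in the coordinates $(u,v)$,
\[
ds^2=-\Omega^2du\,dv+r^2ds^2_{S^2},\qquad r_u<0<r_v,\qquad
A=-4\Omega^{-2}r_ur_v .
\]
Here $\Omega^2=2\chi r_v$, which has the constant value $2/\kappa$ on $u=u_1$.
The Einstein equations read, cf.\ \cite{DR1,M1},
\begin{gather}
\partial_v(\Omega^{-2}r_v)=-4\pi r\Omega^{-2}T_{vv},\qquad
\partial_u(\Omega^{-2}r_u)=-4\pi r\Omega^{-2}T_{uu},\label{ray}\\
\partial_u\partial_v(r^2)=-\tfrac12(1+3r^2)\Omega^2+8\pi r^2T_{uv},\label{wave}\\
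\partial_u\partial_v\log\Omega^2=\frac{1-A}{2r^2}\,\Omega^2-8\pi T_{uv}
-4\pi\Omega^2p_T .\label{curv}
\end{gather}
The tangential pressure $p_T$ satisfies $0\leq\Omega^2p_T\leq2T_{uv}$, because
$\ell^2/r^2\leq q^2$.

Let $Y:=\Omega^2p^u$. The mass shell condition says that $Yp^v=q^2$, so $u$ and
$v$ increase strictly along $\gamma$. The geodesic equation for $p_v=-Y/2$ is
\begin{equation}\label{geo}
\frac{d}{dv}\log Y=\partial_v\log\Omega^2-\frac{2r_v}{r}\,\frac{\ell^2}{r^2q^2}.
\end{equation}
We differentiate $\dot r=r_up^u+r_vp^v$ and use (\ref{ray}), (\ref{wave}),
(\ref{geo}), and the analogue of (\ref{geo}) with $u$ and $v$ exchanged. With
$\hat p:=p^u\partial_u-p^v\partial_v$ the result is
\begin{equation}\label{rddot}
\ddot r=\frac{A\ell^2}{r^3}-\Bigl(r+\frac m{r^2}\Bigr)q^2-4\pi r\,T(\hat p,\hat p)
\leq\frac{Aq^2}{r};
\end{equation}
for Vlasov matter $T(X,X)\geq0$ for every vector $X$.

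We fix $\kappa$ by requiring that $Y(x)=q_1$. Let $v_x$ and $v_y$ be the values
of $v$ at $x$ and $y$. Since $\zeta=v_xY(x)$, it follows from (\ref{fail}) that
\begin{equation}\label{short}
0\leq v_y<v_x<\vartheta R .
\end{equation}

\smallskip
\noindent{\em The region between $\gamma$ and the cone has small area.}\\
Write $\gamma$ as $u=U(v)$. For $s\in[v_y,v_x]$ let
\[
\Delta_s:=\{s\leq v\leq v_x,\ U(v)\leq u\leq u_1\},\qquad
|\Delta_s|:=\iint_{\Delta_s}\Omega^2du\,dv .
\]
On this set $R/4\leq r(u_1,v)\leq r\leq r(U(v),v)\leq2R$. Suppose that
$|\Delta_s|\leq R^2$, which is true for $s$ close to $v_x$. Integrating
(\ref{wave}) over $\Delta_s$ gives
\begin{multline*}
8\pi\iint_{\Delta_s}r^2T_{uv}\,du\,dv+\int_s^{v_x}2rr_v(U(v),v)\,dv\\
=r^2(x)-r^2(u_1,s)+\frac12\iint_{\Delta_s}(1+3r^2)\Omega^2du\,dv\leq8R^2 .
\end{multline*}
Both terms on the left are non-negative. Hence
\[
\iint_{\Delta_s}T_{uv}\,du\,dv\leq C,\qquad
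\int_s^{v_x}\frac{r_v}{r}(U(v),v)\,dv\leq C .
\]
As $\partial_v\log\Omega^2=0$ on $u=u_1$, we infer from (\ref{curv}) and
(\ref{trivial}) that
\[
\int_s^{v_x}\max_{U(v)\leq u\leq u_1}|\partial_v\log\Omega^2(u,v)|\,dv
\leq\iint_{\Delta_s}|\partial_u\partial_v\log\Omega^2|\,du\,dv\leq C .
\]
This has two consequences. First, if $\hat\Omega(u)$ denotes the value of
$\Omega$ at the point $(u,U^{-1}(u))$ of $\gamma$, then
\begin{equation}\label{omega}
C^{-1}\hat\Omega^2(u)\leq\Omega^2(u,v)\leq C\hat\Omega^2(u)\quad\text{on }\Delta_s .
\end{equation}
Second, by (\ref{geo}) the ratio $Y/q_1$ lies between $C^{-1}$ and $C$ on
$\gamma\cap\Delta_s$. The same is true of $q/q_1$, and hence of $p^v/q_1$. Since
$\Omega^2U'=Y/p^v$ along $\gamma$, (\ref{short}) yields
\begin{equation}\label{lengths}
\int_{U(s)}^{u_1}\hat\Omega^2du\leq C\vartheta R,\qquad
\int_s^{v_x}\frac{dv}{p^v}\leq\frac{C\vartheta R}{q_1}.
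\end{equation}
Thus $|\Delta_s|\leq C\vartheta^2R^2\leq R^2/2$ if $\vartheta$ is small. By
continuity in $s$, (\ref{omega}) and (\ref{lengths}) hold for $s=v_y$. In
particular the affine length of $\gamma$ is at most $C\vartheta R/q_1$.

\smallskip
\noindent{\em The radius is almost constant along $\gamma$.}\\
By (\ref{rddot}), $\ddot r\leq Cq_1^2/R$ on $\gamma$. For small $\vartheta$ it
follows that
\[
\dot r(\tau_2)\leq\dot r(\tau_1)+q_1\quad\text{whenever }\tau_1\leq\tau_2 .
\]
Since $\dot r(x)>-q_1$ we get $\dot r>-2q_1$ on $\gamma$, and so
$r\leq R+C\vartheta R<2R$ on $\gamma$. Therefore $y\in\Gamma$, i.e., $v_y=0$.
Now (\ref{fail}) gives $\dot r(y)<q_1$. Hence $\dot r<2q_1$ on $\gamma$, and
\begin{equation}\label{hover}
r\geq R/2-C\vartheta R\geq7R/16\quad\text{on }\gamma .
\end{equation}

\smallskip
\noindent{\em The contradiction.}\\
Along $\Gamma$ the radius decreases from $r(y)\geq7R/16$ to $R/4$. Let $u_2$ be
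the time at which it equals $3R/8$, and let $u\in[u_2,u_1]$. By (\ref{ray}),
$\Omega^{-2}r_v$ is non-increasing in $v$. With (\ref{hover}), (\ref{omega}),
and (\ref{short}) we find that
\[
\frac R{16}\leq\int_0^{U^{-1}(u)}r_v(u,v)\,dv
\leq r_v(u,0)\int_0^{U^{-1}(u)}\frac{\Omega^2(u,v)}{\Omega^2(u,0)}\,dv
\leq C\vartheta R\,r_v(u,0).
\]
Consequently $-r_u=A\Omega^2/(4r_v)\leq C\vartheta\,\hat\Omega^2(u)$ at the
point $(u,0)$. By (\ref{lengths}),
\[
\frac R8=-\int_{u_2}^{u_1}r_u(u,0)\,du\leq C\vartheta^2R,
\]
which is false for small $\vartheta$.
\prfe

\section{Proof of Theorem~\ref{coerc}}

We first derive an inequality with a free test function from an exact expansion
of the mass (Subsection~\ref{basic}). Explicit test functions give part~(a)
(Subsection~\ref{parta}). Part~(b) needs in addition a compactness argument
(Subsection~\ref{partb}). In the first two subsections the constants $c,C>0$
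depend only on $E_*$, a lower bound for $a$, and an upper bound for $\lambda$.

\subsection{The basic inequality}\label{basic}

For $f\in\cS_\eta$ let
\[
w:=f-f_0,\quad h:=m-m_0,\quad\sigma:=\|h\|_\infty,\quad
\theta:=\frac{2h}{rA_0}=1-\frac A{A_0},\quad V:=\chi_0h\,\frac Pr .
\]
Since $0<A\leq1+r^2$ we have $|\theta|\leq1/a$. We define the radius of the core
as
\[
r_c:=\sup\bigl(\{0\}\cup\{r>0\mid\theta(r)\geq1/2\}\bigr).
\]
Then $A\geq A_0/2$ for $r>r_c$, and
\begin{equation}\label{core}
h(r_c)\geq ar_c/4,\qquad r_c\leq4\sigma/a .
\end{equation}
Since $V=\theta\chi_0A_0P/2$ and $\chi_0A_0P/2\leq E_0$,
\begin{equation}\label{Vbound}
|V|\leq E_0/a\ \text{ on } Z,\qquad V\leq E_0/2\ \text{ for } r>r_c .
\end{equation}
Now $\chi_0K=E_0-V$, and $\chi_0'h=\int Vf_0\,d\omega$ by (\ref{chir}). Hence
$(\chi_0h)'=\int(E_0-V)\,w\,d\omega$, i.e.,
\begin{equation}\label{exact}
\chi_0(R)\,h(R)=\int_{\{r<R\}}(E_0-V)\,w\,dz,\qquad0\leq R\leq\infty .
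\end{equation}
For $R=\infty$ the left hand side is $M-M_0$. All integrals converge absolutely,
since $\int\bar Kf\,dz<\infty$ for every state.

We define a Casimir function by a Legendre transformation:
\[
\Psi(e,\ell):=\int_e^\infty F(e',\ell)\,de',\qquad
\Phi(s,\ell):=\sup_{e\geq-1}\bigl(-es-\Psi(e,\ell)\bigr),\quad s\geq0 .
\]
The supremum can be restricted to $e\in[-1,E_*]$, so $\Phi(0,\ell)=0$ and
$\mathrm{Lip}\,\Phi\leq1+E_*$. By concavity in $e$ it is attained at $e=E_0$
when $s=f_0$. For $s=f$ we insert $e=E_0-y$ and obtain
\begin{equation}\label{young}
\Phi(f,\ell)-\Phi(f_0,\ell)+E_0w\geq yw-Q(y)\quad\text{for all } y\leq E_0+1,
\end{equation}
where
\begin{equation}\label{Q}
Q(y)=Q(z,y):=\int_0^y\bigl(F(E_0-t,\ell)-F(E_0,\ell)\bigr)dt,\qquad
0\leq Q(y)\leq\frac\lambda2y^2 .
\end{equation}
Let $\cK:=\{E_0\leq4E_*+1\}$. By (\ref{vol}) this set has finite measure,
$P/r\in L^2(\cK)$, and
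\begin{equation}\label{VL2}
\int_\cK V^2dz\leq C\sigma^2 .
\end{equation}

\begin{lemma}\label{test}
There is a constant $\sigma_0>0$ such that for every $f\in\cS_\eta$ with
$\sigma\leq\sigma_0$ and every measurable function $\varphi$ with
$|\varphi|\leq(1+E_0)/4$,
\[
c\,r_c+\int_{\{r>r_c\}}\varphi\,w\,dz\leq C\eta+\int_\cK Q(V+\varphi)\,dz .
\]
\end{lemma}

\prf
For small $\sigma_0$ we have $r_c\leq1$, and by (\ref{S3}) and (\ref{vol}),
\begin{equation}\label{wcore}
\int_{\{r\leq r_c\}}|w|\,dz\leq C\bigl(r_c^{4/3}+\eta\bigr).
\end{equation}
We add (\ref{S1}) and (\ref{S2}) with $\Theta=\Phi$, and we use (\ref{exact})
for $R=r_c$ and $R=\infty$. This gives
\begin{multline*}
C\eta\geq\chi_0(r_c)h(r_c)+\int_{\{r\leq r_c\}}\bigl(\Phi(f,\ell)-\Phi(f_0,\ell)\bigr)dz\\
+\int_{\{r>r_c\}}\bigl(\Phi(f,\ell)-\Phi(f_0,\ell)+(E_0-V)w\bigr)dz .
\end{multline*}
By (\ref{core}) and (\ref{wcore}) the first two terms on the right add up to at
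least
\[
a^2r_c/4-Cr_c^{4/3}-C\eta\geq a^2r_c/8-C\eta
\]
if $\sigma_0$ is small. In the third term we apply (\ref{young}) with
$y=V+\varphi$, which is admissible since $E_0-y\geq(E_0-1)/4$ by
(\ref{Vbound}). So the integrand is at least $\varphi w-Q(V+\varphi)$. Outside
$\cK$ both $E_0$ and $E_0-y$ exceed $E_*$, and hence $Q(y)=0$ there.
\prfe

Let $D:=\int_{\{r>r_c\}}(1+E_0)|w|\,dz$, and assume that $\sigma\leq\sigma_0$.
The choice $\varphi=s(1+E_0)\,\sign w$ together with (\ref{Q}) and (\ref{VL2})
shows that
\begin{equation}\label{key}
r_c+sD\leq C\bigl(\eta+\lambda\sigma^2+\lambda s^2\bigr),\qquad0\leq s\leq1/4 .
\end{equation}
For $r\leq r_c$ we have $|h|=|\theta|\,rA_0/2\leq Cr_c$. For $r>r_c$ we
integrate (\ref{hode}), starting at $r_c$. With (\ref{wcore}) it follows that
\begin{equation}\label{dist}
\sigma\leq C(r_c+D),\qquad d(f,f_0)\leq C(r_c+D+\eta).
\end{equation}

\subsection{Small steady states}\label{parta}

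Let $f_0=f_\varepsilon$. Then $\lambda=\varepsilon$, $a\geq1/2$, and
$M_0+\int f_0\,dz\leq C\varepsilon$. By (\ref{S1}) and (\ref{S2}),
\[
\sigma\leq d(f,f_0)\leq\int(f+f_0)\,dz+\max\{M,M_0\}\leq C(\varepsilon+\eta).
\]
If $\eta>\varepsilon$, this estimate and (\ref{core}) prove the assertions. So
let $\eta\leq\varepsilon$. Then $\sigma\leq C\varepsilon\leq\sigma_0$ for small
$\varepsilon_0$. We take $s=\kappa\sigma/\varepsilon$ in (\ref{key}), with a
constant $\kappa>0$ so small that $s\leq1/4$. By (\ref{dist}),
\[
\frac{\kappa\sigma^2}{\varepsilon}\leq
C\Bigl(\eta+\varepsilon\sigma^2+\frac{\kappa^2\sigma^2}{\varepsilon}\Bigr).
\]
If we choose first $\kappa$ and then $\varepsilon_0$ small enough, the last two
terms are absorbed, and $\sigma^2\leq C\varepsilon\eta$. Now (\ref{key}) with
$s=\frac14\sqrt{\eta/\varepsilon}$ gives $r_c\leq C\eta$ and
$D\leq C\sqrt{\varepsilon\eta}$. In view of (\ref{dist}) this proves part~(a).

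\subsection{Steady states with positive second variation}\label{partb}

It suffices to find $\sigma_1\in\,]0,\sigma_0]$ and $C>0$ such that
\begin{equation}\label{goal}
\sigma^2\leq C\eta\quad\text{for all }\eta>0\text{ and } f\in\cS_\eta
\text{ with }\sigma\leq\sigma_1 .
\end{equation}
Indeed, (\ref{key}) with $s=\sqrt\eta/4$ then gives $r_c\leq C\eta$ and
$D\leq C\sqrt\eta$. Part~(b) is therefore a consequence of the next lemma, whose
proof follows the scheme of \cite[Lemma~3.1]{GR}.

\begin{lemma}
If there are no such constants, then $\cA(g)\leq0$ for some
$g\in\cX\setminus\{0\}$.
\end{lemma}

\prf
There are $\eta_n>0$ and $f_n\in\cS_{\eta_n}$ with $0<\sigma_n\to0$ and
$\eta_n/\sigma_n^2\to0$. We write $r_n$ for the radius of the core of $f_n$ and
split the exterior of the core into the sets
\[
G_n:=\cK\cap\{r>r_n,\ |w_n|\leq1\},\qquad B_n:=\{r>r_n\}\setminus G_n .
\]

\smallskip
\noindent{\em The weak limit.}\\
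In Lemma~\ref{test} we take $\varphi=\kappa w_n$ on $G_n$,
$\varphi=\kappa(1+E_0)\,\sign w_n$ on $B_n$, and $\varphi=0$ elsewhere. If the
constant $\kappa>0$ is small, then $\lambda\varphi^2\leq\varphi w_n/2$ on $\cK$.
Since $Q(V_n+\varphi)\leq\lambda V_n^2+\lambda\varphi^2$ we obtain, using also
(\ref{wcore}),
\begin{equation}\label{split}
r_n+\int_{\{r\leq r_n\}}|w_n|\,dz+\int_{G_n}w_n^2\,dz
+\int_{B_n}(1+E_0)|w_n|\,dz\leq C\sigma_n^2 .
\end{equation}
Along a subsequence, $g_n:=\mathbf 1_{G_n}w_n/\sigma_n$ converges weakly in
$L^2(\cK)$ to a function $g$, which we extend by zero.

\smallskip
\noindent{\em The limit is not zero.}\\
By (\ref{split}), (\ref{VL2}), and (\ref{Vbound}),
$\int_{\{r>r_n\}}|V_nw_n|\,dz\leq C\sigma_n^2$. Moreover
$|h_n|\leq Cr_n\leq C\sigma_n^2$ for $r\leq r_n$. Hence (\ref{exact}) and
(\ref{split}) show that
\[
\|\chi_0h_n/\sigma_n-H_{g_n}\|_\infty\leq C\sigma_n .
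\]
The functions $E_0\mathbf 1_{\{r<R\}}$, $0\leq R\leq\infty$, form a compact
subset of $L^2(\cK)$, so that $H_{g_n}\to H_g$ uniformly. It follows that
$\|H_g\|_\infty\geq a$ and $g\neq0$. It also follows that
$V_n/\sigma_n\to V_g:=H_gP/r$ pointwise, with $|V_n|/\sigma_n\leq P/r$.

\smallskip
\noindent{\em The constraints.}\\
For $\psi\in C_b^1([0,\infty[^2)$ let $\Theta(s,\ell):=\int_0^s\psi(t,\ell)\,dt$.
We use Taylor's formula on $G_n$ and the Lipschitz bound elsewhere. By
(\ref{split}),
\[
\int\bigl(\Theta(f_n,\ell)-\Theta(f_0,\ell)\bigr)dz
=\sigma_n\int\psi(f_0,\ell)\,g_n\,dz+O(\sigma_n^2).
\]
The left hand side is $O(\eta_n)$ by (\ref{S2}). Dividing by $\sigma_n$ and
passing to the limit we obtain (\ref{constr}).

\smallskip
\noindent{\em The sign of $\cA(g)$.}\\
Let $\phi$ be bounded and supported in $\cK$. For large $n$ we apply
Lemma~\ref{test} with $\varphi=\sigma_n\phi$ and divide by $\sigma_n^2$. Almost
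everywhere,
\[
\sigma_n^{-2}Q(V_n+\sigma_n\phi)\to\tfrac12|F'|\,(V_g+\phi)^2,
\]
and $\lambda(P/r+|\phi|)^2$ is an integrable majorant on $\cK$. The set $B_n$
does not contribute to the limit of the left hand side, because of
(\ref{split}). Thus
\[
\int\phi\,g\,dz\leq\frac12\int_\cK|F'|\,(V_g+\phi)^2dz .
\]
By density this holds for all $\phi\in L^2(\cK)$. For $t>0$ we choose
$\phi=g/(|F'|+t)-V_g$ on $\cK$ and get
\[
\frac12\int\frac{g^2}{|F'|+t}\,dz\leq\int V_g\,g\,dz .
\]
As $t\to0$, monotone convergence shows that $g$ vanishes almost everywhere on
$\{F'=0\}$, that $g\in\cX$, and that $\cA(g)\leq0$.
\prfe

\section{Proof of Proposition~\ref{collapse}}

By (\ref{hode}), truncating a state in height and support lowers $m$, and the
truncations converge to it with respect to $d$. After a mollification we may
therefore assume that the given state $f_1$ lies in $C_c^\infty(Z)$. We add to
it a tiny shell of fast, ingoing particles. The following consequence of
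(\ref{mr}) and (\ref{chir}) will be used twice:
\begin{equation}\label{chirA}
\partial_r(\chi rA)=\chi\Bigl(1+3r^2-\int\frac{q^2}Pf\,d\omega\Bigr).
\end{equation}

\noindent{\em The data.}\\
Let $0<\rho\leq1/3$ be so small that the support of $f_1$ lies in
$\{r>3\rho\}$. Choose
$0\leq\phi\in C_c^\infty(]0.99\rho,\rho[\,\times\,]1,2[^2)$ with
$\int(P/r)\,\phi\,dz=\log100$, and for large $\beta$ let
\[
f(0):=f_1+\beta^{-2}\phi(r,P/\beta,\ell).
\]
The number of particles in the shell is $O(1/\beta)$; here and below the
constants may depend on $\rho$ and $\phi$. The function $\chi(0,\cdot)$ is
constant on $[0,0.99\rho]$ and grows by the factor $100$ across the shell, where
the integral in (\ref{chirA}) is $O(\beta^{-2})$. Integrating (\ref{chirA}) we
find that for large $\beta$,
\[
A(0,r)\geq1/200\ \text{ for } r\leq\rho,\qquad A(0,\rho)\leq1/25 .
\]
The shell has mass at most $\rho$, and by (\ref{hode}) it changes $m$ by at most
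$\rho$ everywhere. So $f(0)$ is a state if $\rho$ is small, and
$d(f(0),f_1)\leq\rho+O(1/\beta)$.

\smallskip
\noindent{\em The center stays empty.}\\
In the maximal solution let $r_1(u)$ and $r_3(u)$ be the ingoing null curves
which start at $0.99\rho$ and $3\rho$. Let $r_2(u)$ solve
\[
r_2'=-\tfrac12\chi A\,(1-A/4),\qquad r_2(0)=\rho .
\]
We have $A\leq2$ on these curves, and $r_1<r_2$. Let $[0,u'[\,\subset[0,u_+[$ be
the maximal interval on which $r_1>\rho/2$ and $r_2<r_3$. We argue on this
interval.

By (\ref{rdot}) no particle crosses $r_1$ or $r_3$ inwards. The particles of the
shell start with $\dot r\leq-\beta/500$, and $\ddot r\leq C$ for
$\rho/2\leq r\leq\rho$ by (\ref{rddot}). For large $\beta$ they therefore keep
$\dot r\leq-\beta/1000<-q$, and their paths have affine length $O(1/\beta)$. In
particular $AP>2q$, so that
\[
\frac{dr}{du}<-\tfrac12\chi A\,(1-A/4),
\]
and they cannot reach $r_2$. Hence there is vacuum for $r<r_1$ and for
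$r_2<r<r_3$. In the latter region $m=m(0,\rho)$, and $\chi$ does not depend on
$r$. It follows that
\[
\frac d{du}\int_{r_2}^{r_3}\frac{dr}A=-\frac18(\chi A)(r_2)\geq\frac12r_2' .
\]
The integral is at least $\rho$ initially, so it remains at least $\rho/2$.

Next, $A>0$ on $r_2$ means that
$r_2(1+r_2^2)>\rho(1+\rho^2)-\rho A(0,\rho)$, which implies $r_2>0.96\rho$. By
(\ref{chirA}),
\[
(r_1^2)'=-(\chi rA)(r_1)\geq2(r_2^2)'-\int_{\{r_1<r<r_2\}}\frac{\chi q^2}Pf\,dz .
\]
Since $\chi\,du/P=d\tau$ along trajectories, the integral of the last term over
$u$ is $O(\beta^{-2})$. Thus $r_1^2\geq0.8\rho^2$ for large $\beta$. Neither of
the two conditions which define $u'$ can fail, and so $u'=u_+$.

\smallskip
\noindent{\em Conclusion.}\\
We use the continuation criterion \cite[Cor.~1.1]{M1}. It is formulated in null
coordinates in which the center is $\{v=u\}$ and infinity is
$\{v-u=\mathrm{const}\}$. It states that a solution on a bounded range of this
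$u$ extends to further cones which reach infinity, provided that $\inf A>0$ and
that $1-A$ is at most a small constant near the future endpoint of the center.

In our case the range is bounded, since the ingoing null curve $r_1$ stays away
from the center, and near the center the solution is vacuum. By maximality,
$\inf A=0$.

Finally, $A\geq1$ for $r\leq\rho/2$ and for $r\geq R_1$, with $R_1$ depending on
$M$. Along ingoing null curves $m$ is non-increasing, cf.\
Subsection~\ref{budgets}, and $\chi\leq1$. For $\rho/2\leq r\leq R_1$ this gives
\[
\frac d{du}(rA)\geq-\frac12(1+3r^2)A\geq-C\,rA .
\]
Hence $A\geq c\,e^{-Cu}$ everywhere, and $\inf A=0$ forces $u_+=\infty$.
\prfe

\section{Appendix: Proof of Lemma~\ref{exist}}

Let $\mathcal B$ be the set of pairs $(\alpha,\chi)$ of continuous functions from
$[0,\infty[$ to $[1/2,1]$, with the supremum distance. For such a pair put
\[
K:=\frac12\Bigl(\alpha\,(1+r^2)P+\frac{q^2}P\Bigr),\qquad
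f:=\varepsilon F(\chi K,\ell),\qquad m(R):=\int_{\{r<R\}}Kf\,dz,
\]
and define a new pair by
\[
\alpha^+(R):=1-\frac{2m(R)}{R(1+R^2)},\qquad
\chi^+(R):=\exp\Bigl(-\int_{\{r>R\}}\frac Pr\,f\,dz\Bigr).
\]
Since $\chi K\geq\bar K/4$, the function $f$ is supported in
$\{\bar K\leq4E_*\}$. On this set $K$, $\chi K$, and $f/\varepsilon$ are bounded
and Lipschitz in $(\alpha,\chi)$, with constants which depend only on $E_*$. By
(\ref{vol}),
\[
m(R)\leq C\varepsilon\min\{R^3,1\},\qquad
\|1-\alpha^+\|_\infty+\|1-\chi^+\|_\infty\leq C\varepsilon .
\]
The same estimates applied to differences show that
$(\alpha,\chi)\mapsto(\alpha^+,\chi^+)$ has Lipschitz constant at most
$C\varepsilon$. For small $\varepsilon$ this map is a contraction of
$\mathcal B$.

At the fixed point $A=\alpha\,(1+r^2)$, and (\ref{mr}) and (\ref{chir}) hold.
Equation (\ref{vlasov}) holds since $f$ is a function of $E$ and $\ell$. The
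right hand side of (\ref{mu}) vanishes, because $K\partial_PE\,f$ is the
$P$-derivative of a function with compact support in $0<P<\infty$. So
$f_\varepsilon:=f$ is a steady state with $a\geq1/2$. The last estimate of the
lemma follows from (\ref{vol}), since $|\chi K-\bar K|\leq C\varepsilon$ on
$\{\bar K\leq4E_*\}$.
\prfe

\end{document}
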